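\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title{Smoothing Higher-Dimensional Cusps via Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The smoothability of a cusp or simple elliptic surface singularity depends only on its topology. For the higher-dimensional analogues of these singularities there is also an analytic obstruction: the volume form must have period zero on every cycle of the link which bounds in the Milnor fiber. We prove that, in every dimension, this is the only obstruction to carrying a smoothing along an equisingular deformation. By the same method, every degeneration of Calabi--Yau manifolds at infinite distance, however singular its minimal model, lies on a boundary divisor along which the logarithmic Kodaira--Spencer map is generically surjective.
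\end{abstract}

\maketitle

\section{Introduction}

An isolated normal Gorenstein singularity $(X,x)$ of dimension $n$ is {\it anticanonical} if blowing up some $\fm_x$-primary ideal gives a resolution $\pi:\tX\to X$ whose reduced exceptional divisor has simple normal crossings and satisfies
$$E=E_1+\cdots+E_k\in|-K_{\tX}|.$$
When $n=2$, these are the simple elliptic and cusp singularities. In higher dimensions they include cones over Calabi--Yau manifolds, as well as ``cusps'' for which the dual complex of $E$ is an $(n-1)$-sphere.

In dimension two, smoothability is a property of the resolution graph. For simple elliptic singularities this is due to Pinkham \cite{Pin74}. For cusps, the precise criterion was conjectured by Looijenga \cite{Loo81} and proved by Gross, Hacking, and Keel \cite{GHK15}. Engel \cite{Eng18} gave a second proof by constructing the normal crossings models of Friedman and Miranda \cite{FM83}. The smoothing components have since been studied in \cite{EF21, PS26}.

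In dimension three and higher, topology does not suffice. Let $L$ be the link of $X$, let $\omega$ generate the dualizing sheaf, and let $M$ be the Milnor fiber of a smoothing. Since $\omega$ deforms to a closed form on $M$, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_\gamma\omega=0\qquad\text{for all }\gamma\in\ker\big(H_n(L)\to H_n(M)\big).
\end{equation}
These periods vary in equisingular families. Our main result, Theorem \ref{main}, is that nothing else goes wrong: {\it a small equisingular deformation of $X$ has a smoothing with Milnor fiber $M$ if and only if it satisfies} \eqref{stokes}. Thus the smoothable locus is a finite union of manifolds, each defined by the vanishing of periods. In dimension three, the condition says that certain local divisor classes survive.

The method also applies to compact Calabi--Yau manifolds. For K3 surfaces, the work of Friedman \cite{Fri83} and Friedman--Scattone \cite{FS86} shows that singular Kulikov models move in a divisor in the boundary of moduli, and realize all nearby limit Hodge structures. In higher dimensions, Kulikov models need not exist \cite{Wan97}. Nevertheless, Theorem \ref{global} shows that {\it every minimal model with reducible central fiber lies on a boundary divisor, at whose general point the volume form and its logarithmic derivatives span $F^{n-1}$ of the limit Hodge structure}. No assumption is made on the singularities of the minimal model.

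In Section 2, we recall the Hodge theory of links and state the period criterion. In Section 3, we show that a connected double locus of a minimal model is smoothed by a single function $\tau$ on its deformation space. In Section 4, we use $\tau$ to turn logarithmic forms into vector fields tangent to the boundary. We deduce the global theorem and a case of Kulikov's theorem for threefolds. In Section 5, we prove the period criterion:

\begin{enumerate}
\item From one smoothing of $X$, we build a minimal model containing a resolution of $X$ as a component. The divisor $\tau=0$ then parametrizes smoothable equisingular deformations of $X$.
\item At a general point of this divisor, we show that every first-order equisingular deformation satisfying \eqref{stokes} is tangent to it. A dimension count finishes the proof.
\end{enumerate}

The closest earlier results concern cones over K3 surfaces. Beauville \cite{Bea04} proved that the anticanonical divisors in a family of Fano threefolds dominate a moduli space of lattice-polarized K3 surfaces, and Coughlan and Sano \cite{CS18} decided which cones over general K3 surfaces are smoothable. The relation between Milnor fibers and local divisor classes goes back to Looijenga and Wahl \cite{LW86}. Friedman and Laza \cite{FL23}, Tenie \cite{Ten26}, and Imagi \cite{Ima26} study deformations of compact varieties with isolated log canonical singularities. We borrow from Namikawa and Steenbrink \cite{NS95} the use of logarithmic forms as first-order deformations, and from Greuel and Looijenga \cite{GL85} the study of a smoothing component through derivations along an arc.

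Logarithmic smoothing theorems \cite{KN94, FFR21, FZ26} prove unobstructedness under local hypotheses on the central fiber. Our central fibers satisfy no such hypotheses, and their deformation spaces may be singular. We use only that one equation defines a divisor, and that a normal space is smooth in codimension one. The price is that we must start from a smoothing. In particular, we do not find an analogue of Looijenga's dual cycle which predicts the possible Milnor fibers.

\section{Background}

We work over $\C$, with germs of complex spaces. We use the following results of Steenbrink \cite{Ste83, Ste85, Ste97}, which are collected in \cite{FL23}, Section 1.

\begin{theorem}\label{steen}
Let $(\tX,E)$ be a log resolution of a normal isolated singularity of dimension $d\geq 3$, with link $L$.
\begin{enumerate}
\item[i.] The complex $\Omega^\bullet_{\tX}(\log E)|_E$ computes $H^*(L,\C)$. Its spectral sequence degenerates at $E_1$ and gives the Hodge filtration of the mixed Hodge structure on $H^*(L)$.
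\item[ii.] $H^q(\tX,\Omega^p_{\tX}(\log E)(-E))=0$ for $p+q>d$.
\item[iii.] If the singularity is Du Bois, for instance log canonical, then $H^1_E(\tX,\Omega^{d-1}_{\tX}(\log E))=0$.
\end{enumerate}
\end{theorem}

From now on, $X$ is an anticanonical singularity of dimension $n\geq3$, with a chosen resolution $(\tX,E)$ as in the introduction. The form $\omega$ trivializes $K_{\tX}+E$. So $F^nH^n(L)=H^0(E,\omega_E)$ is the line spanned by $[\omega]$, and $[g\omega]=g(x)[\omega]$ for every function $g$. Contraction with $\omega$ identifies the logarithmic tangent sheaf $\Theta_{\tX}(-\log E)$ with $\Omega^{n-1}_{\tX}(\log E)$. By Theorem \ref{steen}, restriction to $E$ then gives a surjection
$$\rho:H^1(\tX,\Theta_{\tX}(-\log E))\to\Gr_F^{n-1}H^n(L).$$

\begin{definition}
An {\it equisingular deformation} of $X$ is a deformation of the germ of $\tX$ along $E$, together with a deformation of each $E_i$.
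\end{definition}

By Bingener's theorem \cite{Bin87} and the existence of the relative Douady space, there is a semiuniversal equisingular deformation $(\tX_p,E_p)$, $p\in P$. The tangent space of $P$ at $0$ is the source of $\rho$. Since $X$ is Cohen--Macaulay, $H^1(\tX,\cO)=0$. Hence the family contracts to a flat deformation $X_p$ of $X$ \cite{Rie76}, and $\omega$ extends to a family of generators $\omega_p$. The pairs $(\tX_p,E_p)$ form a differentiably trivial family, so we identify the link of each $X_p$ with $L$. Then $H^n(L)$ is a variation of mixed Hodge structure, and Griffiths' formula gives
\begin{equation}\label{griffiths}
\nabla_\theta[\omega_p]\equiv\pm\rho(\theta)\pmod{F^n}.
\end{equation}

\begin{proposition}\label{smooth}
$P$ is smooth.
\end{proposition}

\begin{proof}
Take an equisingular deformation over $A_k=\C[t]/(t^k)$, and write $\Omega^p_j$ for its relative logarithmic $p$-forms modulo $t^j$. By the $T^1$-lifting criterion \cite{Kaw92}, it suffices to show that $H^1(\Omega^{n-1}_k)\to H^1(\Omega^{n-1}_{k-1})$ is onto. Equivalently, $t^{k-1}:H^2(\Omega^{n-1}_1)\to H^2(\Omega^{n-1}_k)$ must be injective. By Theorem \ref{steen}.ii and induction on $k$, these two groups are unchanged when the sheaves are restricted to the exceptional divisor.

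The restriction of the complex $\Omega^\bullet_k$ computes $H^*(L,A_k)$, which has length $k\dim H^*(L,\C)$. By Theorem \ref{steen}.i, this is the largest possible total length for the cohomology of its terms. So, as in \cite{Del68}, all connecting maps for the $t$-adic filtration on the restricted sheaves vanish.
\end{proof}

We regard a Milnor fiber $M$ as a manifold with an identification $\partial M=L$, up to isotopy. It depends only on the component of $\mathrm{Def}(X)$ containing the smoothing, so $X$ has finitely many Milnor fibers. Define
$$H_M:=\operatorname{im}\big(H^n(M)\to H^n(L)\big).$$
Condition \eqref{stokes} says that $[\omega]\in H_M$.

\begin{lemma}\label{gysin}
Let $L'\supset L$ be the link of the total space of a smoothing with Milnor fiber $M$. Then $H^{n-1}(L')\cong H^{n-1}(M)$, and $H_M$ is the kernel of the Gysin map $H^n(L)\to H^{n+2}(L')(1)$. In particular, $H_M$ is a mixed Hodge substructure.
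\end{lemma}

\begin{proof}
The manifold $L'$ is an open book whose page $M$ is Stein. So for $k\leq n$,
$$H^k(L',M)\cong H^{k-1}(M,L)\cong H_{2n+1-k}(M)=0.$$
This gives the first claim. The Gysin map is Poincar\'e dual to $H^{n-1}(L')\to H^{n-1}(L)$. Its kernel is therefore the annihilator of the image of $H^{n-1}(M)$, which is $H_M$ by Lefschetz duality.
\end{proof}

We can now state the main theorem.

\begin{theorem}[Period Criterion]\label{main}
Let $M$ be a Milnor fiber of an anticanonical singularity $X$ of dimension $n\geq 3$, and set
$$P_M:=\{p\in P:[\omega_p]\in H_M\}.$$
After shrinking $P$, the following hold.
\begin{enumerate}
\item[i.] $X_p$ has a smoothing with Milnor fiber $M$ if and only if $p\in P_M$.
\item[ii.] $P_M$ is a submanifold of codimension $\dim\Gr_F^{n-1}(H^n(L)/H_M)$.
\item[iii.] The locus of smoothable $X_p$ is the union of the $P_M$, as $M$ runs over the Milnor fibers of $X$.
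\end{enumerate}
\end{theorem}

\section{Minimal Models and Their Double Loci}

We treat compact degenerations and smoothings of singularities together.

\begin{definition}\label{model}
A {\it minimal model} is the germ $\cY\to\Delta$ of an algebraic family of $n$-folds over a curve, smooth away from the central fiber $Y_0$, with the following properties: $\cY$ is $\Q$-factorial, $K_{\cY}\sim0$, $Y_0$ is reduced, and $(\cY,Y_0)$ is dlt. We further require one of the following.
\begin{enumerate}
\item[(G)] $\cY\to\Delta$ is projective with connected fibers, and $H^i(Y_t,\cO)=0$ for $i=1,2$ and $t\neq0$.
\item[(L)] There is a projective birational morphism $\cY\to\cX$ onto the total space of a smoothing of $X$, which is an isomorphism away from $x$.
\end{enumerate}
\end{definition}

Every projective algebraic degeneration of Calabi--Yau manifolds with $h^{1,0}=h^{2,0}=0$ has a minimal model after base change; see \cite{NXY19}. Its central fiber is reducible exactly when the degeneration is at infinite Weil--Petersson distance \cite{Wan97, Tos15}. We assume throughout that $Y_0$ is reducible.

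The space $\cY$ has Gorenstein canonical singularities, and $H^i(Y_0,\cO)=0$ for $i=1,2$. In case (G), this vanishing holds because $Y_0$ is Du Bois \cite{KK10}. In case (L), it follows from Grauert--Riemenschneider vanishing, which also gives $H^0(Y_0,\cO)=\cO_{X,x}$. Consequently every small deformation of $Y_0$ has trivial relative dualizing sheaf. It is projective in case (G), and it contracts to a flat deformation of $X$ in case (L).

A {\it double locus} is an irreducible component of the intersection of two components of $Y_0$. It is normal and compact. Let $\cY^{\rm snc}$ be the open set where $(\cY,Y_0)$ has simple normal crossings. The next lemma is a variant of a theorem of Nicaise, Xu, and Yu \cite{NXY19} on one-dimensional strata.

\begin{lemma}\label{snc}
If $C$ is a double locus, then $C-\cY^{\rm snc}$ has codimension at least two in $C$.
\end{lemma}

\begin{proof}
Say $C\subset V_1\cap V_2$, and localize at the generic point $z$ of a divisor of $C$. If $z$ lies on a third component, it is a log canonical center and so lies in $\cY^{\rm snc}$. Suppose that it does not.

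A singular point of a plt surface pair on its boundary curve contributes $1-1/m$ to the different, with $m>1$ (\cite{Kol13}, Chapters 3 and 4). Since $K_{\cY}+Y_0$ is Cartier, all differents here are integral. Applying this twice, we find that $\cY$ is regular at the codimension one points of $V_1$, and that $V_1$ is regular at $z$.

The sheaves $\cO(-V_1)$ and $\cO(-2V_1)$ are Cohen--Macaulay by \cite{KM98}, Corollary 5.25. So their quotient is reflexive of rank one on $V_1$, hence invertible. Lift a generator to a function $f$. The effective $\Q$-Cartier divisor $\operatorname{div}(f)-V_1$ meets the surface $V_1$ at most in $z$, so it is zero. Thus $V_1$ is Cartier and $\cY$ is regular at $z$. By symmetry $V_2$ is regular. Finally, $V_2|_{V_1}=C$ is regular at $z$.
\end{proof}

Next, we fix a deformation space for $Y_0$. In case (G), let $\cY_T\to T$ be the Kuranishi family. In case (L), $Y_0$ is strictly pseudoconvex with compact singular locus. By \cite{Bin87}, its germ along the fiber over $x$ has a convergent, formally semiuniversal deformation, which we again call $\cY_T\to T$.

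For a coherent sheaf $\mathcal M$ on $T$ and $i\geq1$, the cotangent cohomology $T^i(\cY_T/T,\mathcal M)$ is coherent on $T$. In case (L), this holds because it is a coherent sheaf on the contracted family, with support finite over $T$. Generic freeness and the long exact sequence in $\mathcal M$ give generic base change. So Flenner's criterion \cite{Fle81} applies, and the family is formally versal at every $u\in T$ near $0$. We use two consequences.

\begin{enumerate}
\item[(V1)] Let $\Delta\to T$ be an arc through $u$, and let $\cY_\Delta$ be the pulled back family. Every first-order deformation of $\cY_\Delta/\Delta$ is induced by a derivation $\cO_{T,u}\to\cO_{\Delta,0}$.
\item[(V2)] $T$ is smooth at $u$ if $Y_u$ is smooth and either compact or Stein.
\end{enumerate}

\noindent In the compact case, (V2) is the Bogomolov--Tian--Todorov theorem. Flenner's criterion shows in the same way that $P$ is versal at all points near $0$.

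\begin{proposition}\label{tau}
Let $D$ be a connected component of $\operatorname{Sing}(Y_0)\cap\cY^{\rm snc}$. There is a function $\tau\in\cO_{T,0}$ such that, near every point of $D$, the family $\cY_T$ has an equation of the form
$$x_0x_1\cdots x_k=\tau.$$
\end{proposition}

\begin{proof}
Along $D$, the total space $\cY$ is smooth and $Y_0$ is a principal divisor. So $\cT^1_{Y_0}|_D\cong\cO_D$ \cite{Fri83}. By Lemma \ref{snc}, a function on $D$ extends to each double locus meeting $D$. Hence $H^0(D,\cO_D)=\C$.

Let $(R,\fm)$ be the local ring of $T$. By a theorem of Flenner and Kosarew \cite{FK87}, for each $y\in D$ there is a smallest ideal $\fa_y\subset R$ modulo which the deformation of the germ $(Y_0,y)$ is trivial. Put $\fa=\sum_y\fa_y$. This ideal is nonzero because $Y_0$ is smoothable. Near $y$, we may write $\cY_T$ as
$$x_0\cdots x_k=F_y,\qquad F_y\equiv0\pmod\fa.$$

We claim that the class of $F_y$ in $\cT^1_{Y_0}\otimes\fa/\fm\fa$ is independent of choices. By the Artin--Rees lemma, we may check this modulo a high power of $\fm$. The class compares the given family modulo $\fm\fa$ with the trivial one, by means of a trivialization modulo $\fa$. Two trivializations differ by an infinitesimal automorphism of the trivial family. Such an automorphism is the exponential of a vector field, so it lifts modulo $\fm\fa$. This proves the claim.

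The classes therefore glue to an element of
$$H^0(D,\cT^1_{Y_0})\otimes\fa/\fm\fa=\fa/\fm\fa.$$
Let $\tau\in\fa$ represent it. The family is trivial near each $y$ modulo $(\tau)+\fm\fa$, so $\fa=(\tau)$ by Nakayama's lemma. Thus $F_y=\tau u_y$, where $u_y$ generates $\cT^1_{Y_0}$ at $y$. So $u_y$ is a unit, and we absorb it into $x_0$.
\end{proof}

\section{Vector Fields on Smoothing Components}

A {\it smoothing component} of $T$ is an irreducible component whose general fiber is smooth, and also Stein in case (L). Let $S$ be its normalization. Fix $D$ and $\tau$ as in Proposition \ref{tau}. The function $\tau$ vanishes at $0\in S$ but not identically, so
$$B:=\{\tau=0\}_{\rm red}\subset S$$
is a divisor through $0$. It is the locus where the singularities along $D$ persist.

Let $b$ be a general point of any component of $B$, close to $0$. Near $b$, both $S$ and $B$ are smooth, the map $B\to T$ is an immersion, and the fibers off $B$ are as in (V2). We allow ourselves to replace a neighborhood of $b$ by a cyclic cover branched along $B$. We can choose coordinates
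$$(s,y_1,\dots,y_r)$$
at $b$ so that $\tau=s^e$ and the $y_i$ are pulled back from $T$. From now on, $\cY_\Delta$ denotes the family over the transverse disc $\Delta=\{y=0\}$, and $\omega$ is a generator of the relative dualizing sheaf.

Like $Y_0$, the fiber $Y_b$ is nodal in codimension one. So there is an open set $\cY^\circ\subset\cY_\Delta$, with analytic complement of codimension at least three, on which the family is locally either smooth or of the form $x_0x_1=s^l$. Choose a projective log resolution
$$\mu:\cZ\to\cY_\Delta$$
which is an isomorphism where $\cY_\Delta\to\Delta$ is smooth, and is the minimal resolution over $\cY^\circ$. Let $\cZ^\circ=\mu^{-1}(\cY^\circ)$, and let $Z_0$ be the reduced central fiber of $\cZ$.

\begin{proposition}\label{key}
Every class $\eta\in H^1(\cZ^\circ,\Omega^{n-1}_{\cZ/\Delta}(\log Z_0))$ comes from a logarithmic vector field
$$\xi=f(s)\,s\partial_s+\sum_ic_i(s)\,\partial_{y_i},\qquad f,c_i\in\cO_{\Delta,0}.$$
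More precisely, on the locus where $\cY_\Delta\to\Delta$ is smooth, $\eta$ is the contraction of $\omega$ with the Kodaira--Spencer class of $\xi$.
\end{proposition}

\begin{proof}
On $\cZ^\circ$, the form $\omega$ identifies $\Omega^{n-1}_{\cZ/\Delta}(\log Z_0)$ with $\Theta_{\cZ/\Delta}(-\log Z_0)$. Over a chart $x_0x_1=s^l$, the latter sheaf is free. A basis is given by $x_0\partial_{x_0}-x_1\partial_{x_1}$ and the remaining coordinate vector fields. Hence its $R^1\mu_*$ vanishes, and its direct image lies in $\Theta_{\cY^\circ/\Delta}$. So $\eta$ defines a {\it locally trivial} first-order deformation of $\cY^\circ/\Delta$.

The space $\cY_\Delta$ is Cohen--Macaulay, so it has depth at least three along the complement of $\cY^\circ$. As in \cite{Sch71}, the restriction map
$$\operatorname{Ext}^1(\Omega^1_{\cY_\Delta/\Delta},\cO)\to\operatorname{Ext}^1(\Omega^1_{\cY^\circ/\Delta},\cO)$$
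is therefore bijective. Thus our deformation extends to $\cY_\Delta$. By (V1), it is induced by a derivation $\xi:\cO_T\to\cO_{\Delta,0}$.

By (V2), the map $S\to T$ is a local isomorphism along the punctured disc. So $\xi$ has the stated form with $f$ and $c_i$ meromorphic. Since $y_i$ comes from $T$, the function $c_i=\xi(y_i)$ is holomorphic. To treat $f$, consider a chart of Proposition \ref{tau} with $k=1$. There, the deformation induced by $\xi$ is
$$x_0x_1=s^e+\epsilon\,\xi(\tau).$$
It is locally trivial, so $s^e$ divides $\xi(\tau)=efs^e$. Hence $f$ is holomorphic.
\end{proof}

For the rest of this section we are in case (G). Choose the cyclic cover so that the monodromy of $H^n$ around $B$ is unipotent, with logarithm $N$. In a flat frame, write
$$[\omega]=\exp\Big(\frac{\log s}{2\pi i}N\Big)\,\psi(s,y).$$

\begin{theorem}\label{global}
Let $\cY\to\Delta$ be a minimal model of type (G) with reducible central fiber. Let $S$ be the normalization of the component of $\mathrm{Def}(Y_0)$ containing it, and let $B\ni0$ be the divisor above. At a general point $b$ of each component of $B$, the function $\psi$ is holomorphic, and the limit Hodge filtration satisfies
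$$F^n_{\lim}=\langle\psi\rangle,\qquad F^{n-1}_{\lim}=\langle\psi,\ N\psi,\ \partial_{y_1}\psi,\dots,\partial_{y_r}\psi\rangle.$$
That is, the logarithmic Kodaira--Spencer map is surjective at $b$.
\end{theorem}

\begin{proof}
By Steenbrink \cite{Ste77}, the modules $H^q(\cZ,\Omega^p_{\cZ/\Delta}(\log Z_0))$ are free, and they are the Hodge graded pieces of the canonical extension over $\Delta$. Being semi-log-canonical is an open condition in Gorenstein families, so $(\cY_\Delta,Y_b)$ is log canonical by inversion of adjunction \cite{Kaw07}. Hence $\omega$ generates the piece with $p=n$. The same holds on nearby transverse discs. So $\psi$ is holomorphic and spans $F^n_{\lim}$.

Let $\eta\in H^1(\cZ,\Omega^{n-1}_{\cZ/\Delta}(\log Z_0))$. By Proposition \ref{key} and Griffiths' formula, there is a logarithmic vector field $\xi$ with $\nabla_\xi\omega\equiv\pm\eta$ modulo $F^n$ on the punctured disc. By freeness, this also holds at $s=0$. There, $\nabla_{s\partial_s}\omega$ and $\nabla_{\partial_{y_i}}\omega$ take the values $N\psi/2\pi i$ and $\partial_{y_i}\psi$.
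\end{proof}

The next corollary applies, for instance, to Type II degenerations of threefolds.

\begin{corollary}
Suppose that $N^{n-2}\psi\neq0$ and $N^{n-1}\psi=0$ at $b$. Then $\Gr^W_{2n-2}H^n$ is a polarized Hodge structure of K3 type, and its period map on $B$ is a submersion to the period domain at $b$.
\end{corollary}

\begin{proof}
The hypothesis says that $\psi$ has type $(n,n-2)$ in the limit mixed Hodge structure. So $\Gr^W_{2n}=0$, and $\Gr^W_{2n-2}$ is primitive with Hodge numbers $(1,h,1)$ for some $h$. The vector $N\psi$ maps to zero in this graded piece. By Theorem \ref{global}, the $\partial_{y_i}\psi$ span its $(n-1,n-1)$ part.
\end{proof}

A {\it Kulikov model} is a semistable model with trivial canonical bundle. For threefolds, a perturbation removes one obstacle to its existence.

\begin{corollary}\label{kulikov}
Suppose that $n=3$, and that $(\cY,Y_0)$ has simple normal crossings away from finitely many isolated hypersurface singularities of $Y_0$. Then $Y_b$ has normal crossings, and $\cY_\Delta$ has a Kulikov model after base change.
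\end{corollary}

\begin{proof}
Suppose that an isolated singular point $z$ persists on $Y_b$. It is a canonical hypersurface singularity, and it is equisingular along $B$ because $b$ is general. Let $V\subset H^3(Y_s,\mathbb R)$ be the $N$-invariant subspace spanned by the Poincar\'e duals of its vanishing cycles.

First, $V\neq0$. Indeed, consider the Brieskorn module $\omega_{\cY_\Delta/\Delta,z}/d\Omega^2_{\cY_\Delta/\Delta,z}$. It is coherent over $\Delta$, and its general fiber is $H^3$ of the Milnor fiber \cite{Gre75}. Its special fiber is $H''/gH''$, where $g$ is an equation of $Y_b$ and $H''=\Omega^4_{\C^4}/dg\wedge d\Omega^2_{\C^4}$. By the Brieskorn--Sebastiani theorem, these two fibers have the same dimension, so the module is free. The generator $\omega$ is nonzero in $H''/gH''$, since $g$ and $dg$ vanish at $z$. Hence $\omega$ has a nonzero period on some vanishing cycle.

Next, $(\cY_\Delta,Y_b)$ is plt at $z$ after any base change. So on a semistable resolution, $\omega$ vanishes as a logarithmic form along the divisor over $z$. The relative logarithmic de Rham complex restricted to that divisor computes the cohomology of the Milnor fiber \cite{Ste77}. Therefore $\psi(0,y)\perp V$ for all $y$. Theorem \ref{global} now gives
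$$V\subset(F^2_{\lim})^\perp=F^2_{\lim}.$$
But $V$ contains a nonzero real vector in $\ker N\subset W_3$, while $F^2\cap\overline{F^2}\cap W_3=0$. This is a contradiction.

Applying Proposition \ref{tau} to each component $D$, we see that $\cY_\Delta$ is everywhere either smooth over $\Delta$ or of the form $x_0\cdots x_k=s^l$. Toroidal semistable reduction \cite{KKMS73} gives a Kulikov model.
\end{proof}

We do not know whether Corollary \ref{kulikov} holds without the hypothesis on the singularities.

\section{A Proof of the Period Criterion}

We return to an anticanonical singularity $X$. We first need a minimal model which has simple normal crossings along a resolution of $X$. Its singularities elsewhere will not matter.

\begin{proposition}\label{exist}
Let $M$ be a Milnor fiber of $X$. There is a minimal model of type (L) with Milnor fiber $M$, in which the strict transform of $X$ lies in $\cY^{\rm snc}$ and is a projective toroidal modification of $(\tX,E)$.
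\end{proposition}

\begin{proof}
The semiuniversal deformation of $X$ is algebraic \cite{Elk73}, so $M$ comes from an algebraic smoothing. Let $R$ be the local ring of its total space, with parameter $t$. Write $\tX$ as the blow-up of an $\fm_x$-primary ideal $I$, with preimage $\tilde I\subset R$. By the Artin--Rees lemma, there is a $c$ such that $\tilde I^k\cap tR\subset t\tilde I^{k-c}$ for all $k$, where $\tilde I^j=R$ for $j\leq0$. Choose $m>c$ and put
$$R'=R[s]/(s^m-t),\qquad J=(\tilde I,s)\subset R'.$$
For $k\geq1$ we have
$$J^k=\tilde I^k+sJ^{k-1},\qquad\tilde I^k\cap sR'=\tilde I^k\cap tR\subset sJ^k.$$
So the surjection $J^k\to I^k$ has kernel $sJ^{k-1}$. Moreover, the inclusions $\tilde I^k\subset J^k$ induce a section of graded rings
$$\sigma:\bigoplus I^k\to\bigoplus J^k/sJ^k.$$
In particular, $\operatorname{gr}_JR'=(\operatorname{gr}_I\cO_X)[s]$.

Consider the chart $R'[J/f]$ of the blow-up of $J$, for $f\in\tilde I$, and let $v=s/f$. The Cartier divisor $v=0$ is a chart of $\tX$, so the blow-up is smooth along $\tX$. Locally on $\tX$, the function $f$ is a unit times a monomial $\prod x_i^{a_i}$ in equations of the $E_i$. Lifting the unit and the $x_i$ by $\sigma$, we get the same relation on the blow-up modulo $s=vf$. Hence near $\tX$,
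$$s=(\text{unit})\cdot v\prod x_i^{a_i}.$$

Let $\cY_1$ be the normalized blow-up. By the description of $\operatorname{gr}_JR'$, its exceptional divisors $V_i$ correspond bijectively to the $E_i$. So its reduced central fiber $\tX+\sum V_i$ has simple normal crossings near $\tX$. Adjunction to $\tX$ shows that $K_{\cY_1}+\tX+\sum V_i$ is the pullback of the log canonical divisor of $(\operatorname{Spec}R',X)$. That pair is log canonical by \cite{Kaw07}.

Take a log resolution of $\cY_1$ which preserves the simple normal crossings locus, and apply toroidal semistable reduction \cite{KKMS73}. We obtain a semistable model $\cY_2$ mapping to a normalized base change $\cY_1'$ of $\cY_1$. Base change and toroidal modifications are log crepant. Thus $K_{\cY_2}\sim F$, where $F$ is effective, exceptional over $\cY_1'$, and zero over a neighborhood of $\tX$.

Run a minimal model program for $\cY_2$ over $\cY_1'$ \cite{BCHM10}. It contracts $F$ by the negativity lemma, and it changes nothing over the neighborhood of $\tX$. Since the central fiber is principal, it also preserves the dlt property. The result is the required model.
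\end{proof}

A toroidal modification of $(\tX,E)$ extends over $P$, and it does not change $H^1(\Theta_{\tX}(-\log E))$. By Proposition \ref{smooth}, it does not change $P$. So we may assume that the strict transform in Proposition \ref{exist} is $\tX$ itself.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma\subset P$ be the set of $p$ such that $X_p$ has a smoothing with Milnor fiber $M$. The semiuniversal deformation of $X$ is versal for $X_p$. By equisingularity, its smooth fibers near $X_p$ differ from Milnor fibers of $X_p$ only by a collar. So $\Sigma$ is the preimage of a union of components of $\mathrm{Def}(X)$, and is therefore analytic. Also, every Milnor fiber of $X_p$ is a Milnor fiber of $X$, so iii.\ follows from i.

Put $c=\dim\Gr_F^{n-1}(H^n(L)/H_M)$, computed for $X$. This number is the same for all $p\in\Sigma$ near $0$. Indeed, $H_M$ is a mixed Hodge substructure at every such $p$, by Lemma \ref{gysin}. The numbers $\dim F^j\Gr^W_kH_M$ are upper semicontinuous in $p$, and those for $j$ and $k+1-j$ have a constant sum.

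\smallskip
{\bf Upper bound.} By \eqref{stokes}, we have $\Sigma\subset P_M$. The set $P_M$ is the zero locus of the map
$$P\to H^n(L)/H_M,\qquad p\mapsto[\omega_p].$$
By \eqref{griffiths} and the surjectivity of $\rho$, this map has rank $c$ at $0$. Choosing $c$ of its coordinates with independent differentials, we obtain a connected submanifold $P'\subset P$ of codimension $c$ such that
$$\Sigma\subset P_M\subset P'.$$
It suffices to find points arbitrarily close to $0$ at which $\Sigma$ has codimension at most $c$.

\smallskip
{\bf Construction.} Take the model $\cY$ of Proposition \ref{exist}. It is induced by a formal arc in $T$, which we approximate to high order by a convergent arc \cite{Art68}. The resulting family agrees with $\cY$ to high order, and the same is true of their contractions. A power of the parameter lies in the ideal of the non-smooth locus, and this property persists under approximation. So the general fiber and its contraction are both smooth. The map between them preserves volume forms, so it is an isomorphism. The Milnor fiber is still $M$, since a smoothing arc in $\mathrm{Def}(X)$ lies on a unique component, and a high enough jet determines that component.

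Let $S$ be the normalization of the smoothing component containing this arc. Let $D$ be the component of $\operatorname{Sing}(Y_0)\cap\cY^{\rm snc}$ containing $E$, and let $B\subset S$ be the associated divisor. By Proposition \ref{tau}, the family over $B$ is locally trivial along $E$. So it contains an equisingular deformation $(\tX_b,E_b)$ of $(\tX,E)$. Each $X_b$ is a limit of smooth fibers over $S$. Hence the classifying map $B\to P$ has image in $\Sigma$.

\smallskip
{\bf Tangent vectors.} Let $b\in B$ be general. We claim that the image of the Kodaira--Spencer map
$$\kappa:T_bB\to H^1(\tX_b,\Theta(-\log E_b))$$
contains every $\theta$ with $\rho(\theta)\in\Gr_F^{n-1}H_M$. These $\theta$ form a subspace of codimension $c$.

We use the notation of Section 4. The family $\cY_\Delta$ contracts to a smoothing of $X_b$, and $\cZ$ is a log resolution of its total space. Let $G$ be the exceptional divisor and $L'$ the link. Write $Z_0=X'+G$ and $E'=X'\cap G$, so that $(X',E')$ dominates $(\tX_b,E_b)$. The residue sequence
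$$0\to\Omega^n_{\cZ}(\log G)\to\Omega^n_{\cZ}(\log Z_0)\to\Omega^{n-1}_{X'}(\log E')\to0$$
stays exact on restriction to $G$. Its connecting maps give a commutative square
$$\begin{array}{ccc}
H^1(X',\Omega^{n-1}_{X'}(\log E'))&\longrightarrow&H^2(\cZ,\Omega^n_{\cZ}(\log G))\\[2pt]
\downarrow&&\downarrow\\[2pt]
\Gr_F^{n-1}H^n(L)&\longrightarrow&\Gr_F^nH^{n+2}(L').
\end{array}$$
The bottom arrow is the Gysin map, up to a nonzero constant. The right arrow is injective by Theorem \ref{steen}.ii, because $n+2>\dim\cZ$. So by Lemma \ref{gysin}, the pullback of $\theta\lrcorner\,\omega$ to $X'$ is the residue of a class in $H^1(\cZ,\Omega^n_{\cZ}(\log Z_0))$.

On $\cZ^\circ$ there is an exact sequence
$$0\to\Omega^{n-1}_{\cZ/\Delta}(\log Z_0)\xrightarrow{\ \frac{ds}{s}\wedge\ }\Omega^n_{\cZ}(\log Z_0)\to\cO\to0.$$
Since $\cY^\circ$ has rational singularities, and $\cY_\Delta$ has depth at least three along its complement,
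$$H^1(\cZ^\circ,\cO)=H^1(\cY^\circ,\cO)=H^1(\cY_\Delta,\cO)=0.$$
So our class lifts to $\eta\in H^1(\cZ^\circ,\Omega^{n-1}_{\cZ/\Delta}(\log Z_0))$. The restriction of $\eta$ to $U=\tX_b-E_b$ is $\theta\lrcorner\,\omega$.

Let $\xi$ be the vector field given by Proposition \ref{key}. Its value at $s=0$ is the vector $w=\sum c_i(0)\partial_{y_i}$, which is tangent to $B$. The classes $\kappa(w)$ and $\theta$ agree on $U$. By Theorem \ref{steen}.iii, they are equal. This proves the claim.

\smallskip
{\bf Dimension count.} Let $p\in P$ be the image of $b$, and let $P_b$ be the semiuniversal base of $(\tX_b,E_b)$. By versality, the germ $(P,p)$ is smooth over $P_b$, and $\Sigma$ is the preimage of the analogous locus $\Sigma_b\subset P_b$. The classifying map $(B,b)\to P_b$ lands in $\Sigma_b$ and has differential $\kappa$. Thus
$$\dim\Sigma_b\geq\operatorname{rank}\kappa\geq\dim P_b-c.$$
So $\Sigma$ has codimension at most $c$ at $p$. We conclude that $\Sigma=P_M=P'$.
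\end{proof}

\begin{corollary}
Consider an equisingular family of anticanonical singularities over a connected base, in which the line $\C[\omega]\subset H^n(L,\C)$ is locally constant. If one member is smoothable, then all are, with the same Milnor fibers.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the set of Milnor fibers is locally constant on the base.
\end{proof}

\begin{corollary}\label{three}
Let $n=3$. Then $X_p$ has a smoothing with Milnor fiber $M$ if and only if every class in the image of $H^2(M,\Z)\to H^2(L,\Z)$ is the Chern class of a line bundle on the punctured germ of $X_p$. This locus is smooth of codimension $b_2(M)$.
\end{corollary}

\begin{proof}
By the exponential sequence and local duality, $\alpha\in H^2(L,\Z)$ is a Chern class if and only if $\int_L\alpha\wedge g\omega_p=0$ for every function $g$. As $[g\omega_p]$ is a multiple of $[\omega_p]$, it is enough to take $g=1$. So the condition is that $[\omega_p]\in H_M$.

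The weights of $H^3(L)$ are at least four \cite{Ste83}, and $H^3(L)/H_M$ has $F^3=0$. So this quotient is of type $(2,2)$. It is dual to $H^2(M)$, which injects into $H^2(L)$.
\end{proof}

\begin{example}
Let $F$ be a smooth toric Fano threefold. Let $\cX$ be its anticanonical cone, obtained by contracting the zero section of $K_F$. Let $g\in H^0(-K_F)$ define the toric boundary, and let $h\in H^0(-2K_F)$ be general. Consider the germ
$$X=\{g+h=0\}\subset\cX.$$
If $u$ is a fiber coordinate on $K_F$, the strict transform of $X$ is $g+uh=0$. Its exceptional divisor is a copy of the toric boundary, and it is anticanonical by adjunction. The only singularities of the strict transform are nodes, at the points where $h$ vanishes on a double curve. Blowing up the exceptional components one at a time resolves them. So $X$ is an anticanonical singularity whose dual complex is a two-sphere.

The function $g+h$ is a smoothing of $X$ with total space $\cX$. By Lemma \ref{gysin}, its Milnor fiber has $b_2(M)=b_2(F)-1$. Now apply Corollary \ref{three}. For $F=\mathbb P^3$, every small equisingular deformation of $X$ is smoothable. For $F=(\mathbb P^1)^3$, this smoothing survives exactly along a submanifold of codimension two in $P$.
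\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[Art68]{Art68} M. Artin, {\it On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem[Bea04]{Bea04} A. Beauville, {\it Fano threefolds and K3 surfaces}, in The Fano Conference, Univ. Torino, 2004.

\bibitem[Bin87]{Bin87} J. Bingener, {\it Local moduli for strictly pseudoconvex spaces}, Publ. RIMS 23 (1987). Full proofs are in J. Bingener with S. Kosarew, {\it Lokale Modulr\"aume in der analytischen Geometrie}, Vieweg, 1987.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon, and J. McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[CS18]{CS18} S. Coughlan and T. Sano, {\it Smoothing cones over K3 surfaces}, \'Epijournal G\'eom. Alg\'ebrique 2 (2018).

\bibitem[Del68]{Del68} P. Deligne, {\it Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

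\bibitem[Elk73]{Elk73} R. Elkik, {\it Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem[Eng18]{Eng18} P. Engel, {\it Looijenga's conjecture via integral-affine geometry}, J. Differential Geom. 109 (2018).

\bibitem[EF21]{EF21} P. Engel and R. Friedman, {\it Smoothings and rational double point adjacencies for cusp singularities}, J. Differential Geom. 118 (2021).

\bibitem[FFR21]{FFR21} S. Felten, M. Filip, and H. Ruddat, {\it Smoothing toroidal crossing spaces}, Forum Math. Pi 9 (2021).

\bibitem[FZ26]{FZ26} S. Felten and M. Zach, {\it Log Hodge-de Rham degeneration beyond the toroidal case}, arXiv:2611.19580.

\bibitem[Fle81]{Fle81} H. Flenner, {\it Ein Kriterium f\"ur die Offenheit der Versalit\"at}, Math. Z. 178 (1981).

\bibitem[FK87]{FK87} H. Flenner and S. Kosarew, {\it On locally trivial deformations}, Publ. RIMS 23 (1987).

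\bibitem[Fri83]{Fri83} R. Friedman, {\it Global smoothings of varieties with normal crossings}, Ann. of Math. 118 (1983).

\bibitem[FL23]{FL23} R. Friedman and R. Laza, {\it Deformations of Calabi-Yau varieties with isolated log canonical singularities}, arXiv:2306.03755.

\bibitem[FM83]{FM83} R. Friedman and R. Miranda, {\it Smoothing cusp singularities of small length}, Math. Ann. 263 (1983).

\bibitem[FS86]{FS86} R. Friedman and F. Scattone, {\it Type III degenerations of K3 surfaces}, Invent. Math. 83 (1986).

\bibitem[Gre75]{Gre75} G.-M. Greuel, {\it Der Gau\ss-Manin-Zusammenhang isolierter Singularit\"aten von vollst\"andigen Durchschnitten}, Math. Ann. 214 (1975).

\bibitem[GL85]{GL85} G.-M. Greuel and E. Looijenga, {\it The dimension of smoothing components}, Duke Math. J. 52 (1985).

\bibitem[GHK15]{GHK15} M. Gross, P. Hacking, and S. Keel, {\it Mirror symmetry for log Calabi-Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).

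\bibitem[Ima26]{Ima26} Y. Imagi, {\it Deformations of compact Calabi--Yau and Fano varieties with isolated singularities}, arXiv:2609.00758.

\bibitem[Kaw07]{Kaw07} M. Kawakita, {\it Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).

\bibitem[Kaw92]{Kaw92} Y. Kawamata, {\it Unobstructed deformations. A remark on a paper of Z. Ran}, J. Algebraic Geom. 1 (1992).

\bibitem[KN94]{KN94} Y. Kawamata and Y. Namikawa, {\it Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi-Yau varieties}, Invent. Math. 118 (1994).

\bibitem[KKMS73]{KKMS73} G. Kempf, F. Knudsen, D. Mumford, and B. Saint-Donat, {\it Toroidal Embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Kol13]{Kol13} J. Koll\'ar, {\it Singularities of the Minimal Model Program}, Cambridge Univ. Press, 2013.

\bibitem[KK10]{KK10} J. Koll\'ar and S. Kov\'acs, {\it Log canonical singularities are Du Bois}, J. Amer. Math. Soc. 23 (2010).

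\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, {\it Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem[Loo81]{Loo81} E. Looijenga, {\it Rational surfaces with an anticanonical cycle}, Ann. of Math. 114 (1981).

\bibitem[LW86]{LW86} E. Looijenga and J. Wahl, {\it Quadratic functions and smoothing surface singularities}, Topology 25 (1986).

\bibitem[NS95]{NS95} Y. Namikawa and J. Steenbrink, {\it Global smoothing of Calabi-Yau threefolds}, Invent. Math. 122 (1995).

\bibitem[NXY19]{NXY19} J. Nicaise, C. Xu, and T. Y. Yu, {\it The non-archimedean SYZ fibration}, Compos. Math. 155 (2019).

\bibitem[PS26]{PS26} H. Park and D. Shin, {\it Smoothing components of cusp singularities}, arXiv:2612.21392.

\bibitem[Pin74]{Pin74} H. Pinkham, {\it Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque 20 (1974).

\bibitem[Rie76]{Rie76} O. Riemenschneider, {\it Familien komplexer R\"aume mit streng pseudokonvexer spezieller Faser}, Comment. Math. Helv. 51 (1976).

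\bibitem[Sch71]{Sch71} M. Schlessinger, {\it Rigidity of quotient singularities}, Invent. Math. 14 (1971).

\bibitem[Ste77]{Ste77} J. Steenbrink, {\it Mixed Hodge structure on the vanishing cohomology}, in Real and Complex Singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem[Ste83]{Ste83} J. Steenbrink, {\it Mixed Hodge structures associated with isolated singularities}, Proc. Sympos. Pure Math. 40, Part 2 (1983).

\bibitem[Ste85]{Ste85} J. Steenbrink, {\it Vanishing theorems on singular spaces}, Ast\'erisque 130 (1985).

\bibitem[Ste97]{Ste97} J. Steenbrink, {\it Du Bois invariants of isolated complete intersection singularities}, Ann. Inst. Fourier 47 (1997).

\bibitem[Ten26]{Ten26} A. Tenie, {\it Global smoothing of singular Fano and Calabi-Yau varieties}, arXiv:2602.07615.

\bibitem[Tos15]{Tos15} V. Tosatti, {\it Families of Calabi-Yau manifolds and canonical singularities}, Int. Math. Res. Not. (2015).

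\bibitem[Wan97]{Wan97} C.-L. Wang, {\it On the incompleteness of the Weil-Petersson metric along degenerations of Calabi-Yau manifolds}, Math. Res. Lett. 4 (1997).

\end{thebibliography}

\end{document}
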